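\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\theoremstyle{definition}
\newtheorem{defs}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[defs]{Lemma}
\newtheorem{prop}[defs]{Proposition}
\newtheorem{ths}[defs]{Theorem}
\newtheorem{cor}[defs]{Corollary}
\newtheorem*{NNths}{Theorem}
\newtheorem*{APlem}{Lemma A}
\theoremstyle{remark}
\newtheorem{rem}[defs]{Remark}
\newtheorem*{NNrem}{Remark}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title[Long trajectories of quadratic differentials]
{Long trajectories of quadratic differentials on $\mathbb{CP}^1$ and on hyperelliptic Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Configurations of saddle connections, volumes and Siegel--Veech constants are known for all strata of quadratic differentials on $\CP$. They tell how many long trajectories a flat sphere carries, but not how these trajectories lie on it. We show that the Masur--Veech measure in genus zero is exactly solvable: cut along a saddle connection between two poles, the surface is described by a uniform plane tree carrying an explicit branching random walk.

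We deduce that a straight line needs a length $\exp(n^{1/4}W_n)$ to fill a random flat sphere with $n$ poles and simple zeroes, where $W_n$ converges in law to a multiple of the width of the Brownian snake. In an arbitrary stratum $\Q(d_1,\dots,d_k)$ on $\CP$, the largest gap left by a typical long saddle connection between two poles exceeds the mean gap by a factor whose logarithm is of order $(\sum d_i^2)^{1/4}$. For closed geodesics in hyperelliptic components this logarithm is of order $\sqrt g$, and we find its limit law.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A meromorphic quadratic differential on $\CP$ with at most simple poles turns the sphere into a flat surface whose cone angles are multiples of $\pi$. Such spheres arise by doubling right-angled billiard tables, and as quotients of hyperelliptic translation surfaces. Boissy \cite{Bo} listed the configurations of saddle connections that they carry. Athreya, Eskin and Zorich \cite{AEZ} then computed the Siegel--Veech constant of each configuration, and proved Kontsevich's formula for the volumes of the strata. So the \emph{number} of long trajectories of each type is known.

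Much less is known about the way a long trajectory is spread over the surface. In a fixed stratum, almost every line is equidistributed \cite{KMS}, with a power saving \cite{Zo,Fo}. The constants in these theorems depend on the stratum, and the effective versions \cite{Vo} only bound them from above. On the torus, the distribution of the gaps left by a long segment is explicit \cite{MS}. For surfaces with many singularities, recent work deals with volumes and with statistics of saddle connections, see \cite{MRR,FS} for large genus and \cite{RZ} for many poles. To our knowledge, the time that a line needs to fill such a surface has not been determined in any family of strata.

In this article we determine it for the principal strata in genus zero. A surface of area one with $n$ singularities has details of size $n^{-1/2}$, and one might expect the answer to be polynomial in $n$. It is not. Take a random surface in $\Q_1(1^{n-4},-1^n)$, and let $F_n$ be the length after which the horizontal line issued from a pole is $n^{-1}$-dense. We prove (Theorem \ref{th:fill}) that
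\[
\frac{\log F_n}{\pi\,(2n/9)^{1/4}}\ \longrightarrow\ \max Z-\min Z \quad\text{in law},
\]
where $Z$ is the head of the Brownian snake. We also find the limit law of the area visited at each earlier time. Up to a constant, $\max Z-\min Z$ is the random variable that Chassaing and Schaeffer \cite{CS} obtained for the radius of a random quadrangulation. Here the part of the distance is played by the logarithm of the time.

This is deduced from an exact description of the Masur--Veech measure, valid in every stratum on $\CP$ (Theorem \ref{th:exact}). It concerns a saddle connection joining two poles, that is, configuration d) of \cite[Example 2.1]{Bo}. Its complement is a union of rectangles arranged along a plane tree. We show that the tree is uniform, that the areas of the rectangles are uniform on a simplex, and that the logarithms of their heights form a branching random walk with explicit steps. The weight of a vertex turns out to be the factor attached to a singularity in Kontsevich's formula.

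We then estimate the largest gap left by such a saddle connection, uniformly over all strata on $\CP$ (Theorem \ref{th:all}). The laws that we compute are seen on individual surfaces, among them almost all right-angled billiards (Theorem \ref{th:indiv} and Corollary \ref{cor:bill}). Passing to a double cover gives the corresponding statement for closed geodesics in hyperelliptic components, with an explicit limit law in large genus (Theorem \ref{th:hyp}). The appendix contains the estimates that we need on one particular random walk.

The decomposition into rectangles is that of Veech \cite{Ve}; see \cite{BL} for quadratic differentials. Our contribution is the computation of its law. The use of labelled trees comes from the theory of planar maps \cite{CS}, and Budd and Curien \cite{BC} used such trees for hyperbolic punctured spheres. The scale in Theorem \ref{th:all} is the one found by Marzouk \cite{Mz} for maps with prescribed degrees, and our proof of the upper bound follows his method.

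Two limitations should be mentioned. Our labels are logarithms of return times and not flat distances, so we do not prove that the flat metric converges to the Brownian sphere. Outside the principal strata, our asymptotic results concern saddle connections and closed geodesics, and not the infinite line issued from a pole.

\subsection{Basic definitions}\label{sec:def}

We refer to \cite{MT,AEZ} for the facts recalled here. Let $\Q=\Q(d_1,\dots,d_k)$ be a stratum on $\CP$ with numbered singularities $P_1,\dots,P_k$. We have $\sum d_i=-4$ and $d_i\ge-1$, and we assume $d_i\neq0$. The point $P_i$ has cone angle $(d_i+2)\pi$, and $d_i+2$ vertical separatrices. There are at least four poles.

The periods of paths joining singularities give linear local coordinates on $\Q$, of complex dimension $k-2$. The surfaces whose periods all lie in $\mathbb Z+i\mathbb Z$ form a lattice in each chart, and we normalize the Lebesgue measure by this lattice. If $S$ has law proportional to $e^{-\Area}\times$Lebesgue, then its area is independent of its rescaling to area one. The law $\mu_1$ of this rescaling is the Masur--Veech probability measure on $\Q_1=\{\Area=1\}$. It is invariant under $\mathrm{SL}(2,\mathbb R)$. We use Keane's criterion: if there is no vertical saddle connection, then every vertical half-leaf that avoids the singularities is dense.

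\begin{defs}
Let $I$ be a straight segment on $S$. Let $h$ be the supremum of the lengths of the segments that are perpendicular to the direction of $I$ and that meet neither $I$ nor a singularity. The \emph{gap} of $I$ is
\[
G(S,I)=\frac{|I|\cdot h}{\Area(S)}.
\]
\end{defs}

When the perpendicular flow is minimal, its mean return time to $I$ is $\Area(S)/|I|$. So $G$ is the ratio of the longest return time to the mean one. If $I$ is horizontal, $G$ is invariant under diagonal matrices.

The next theorem is only used in section \ref{sec:hyp}. As usual, it is applied to quadratic differentials through the orientation cover. We write $g_t=\operatorname{diag}(e^{-t},e^t)$, and $r_\theta$ for the rotation of angle $\theta$.

\begin{NNths}[A. Eskin, M. Mirzakhani, A. Mohammadi \cite{EMM}]
There are countably many $\mathrm{GL}^+(2,\mathbb R)$-orbit closures in a stratum, and they are locally unions of complex linear subspaces. If the $\mathrm{SL}(2,\mathbb R)$-orbit of $S$ is dense in $\Q_1$, then for $\varphi\in C_c(\Q_1)$,
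\[
\frac1{2\pi\tau}\int_0^\tau\!\!\int_0^{2\pi}\varphi(g_tr_\theta S)\,d\theta\,dt\ \xrightarrow[\tau\to\infty]{}\ \int\varphi\,d\mu_1 .
\]
\end{NNths}

By the integrability estimates of Eskin and Masur \cite[\S5]{EM}, the same limit holds for $\varphi(S)=\sum_\gamma f(\hol\gamma)$, where $f$ is continuous with compact support and $\gamma$ runs over the saddle connections joining two poles. This is how the counting theorem of \cite{EMM} is obtained.

\subsection{Weighted trees}\label{sec:trees}

A \emph{plane tree} is a finite tree with numbered vertices and a cyclic order on the edges at each vertex. A vertex of degree $m$ has $m$ \emph{corners}. Each end of an edge lies between two corners, which coincide if this end is a leaf.

\begin{defs}
A \emph{weighted tree} $(T,a,\lambda)$ is a plane tree $T$ with a number $a_c>0$ for each corner and a number $\lambda_e>0$ for each edge, subject to the following \emph{matching condition}: the sum of the two corners at one end of an edge $e$ equals the sum of the two corners at the other end. This common value is the \emph{height} $h_e$. We put $\Lambda=\sum_e\lambda_e$ and call $X_e=\log h_e$ the \emph{label} of $e$. The \emph{shape} of the weighted tree is its class modulo multiplication of $a$ and of $\lambda$ by two positive constants.
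\end{defs}

A weighted tree defines a flat disc $D(T,a,\lambda)$. Take a rectangle of width $\lambda_e$ and height $h_e$ for each edge, and divide each vertical side into two segments whose lengths are the two corners at that end. Glue together the two segments that belong to the same corner. The disc has a horizontal geodesic boundary of length $2\Lambda$, and a cone point of angle $m\pi$ for each vertex of degree $m$. The number $a_c$ is the length of a vertical segment from a cone point to the boundary.

Consider the probability density
\[
p(x)=\frac1{2\pi\cosh(x/2)} .
\]
A \emph{bridge of length $m$} is a random sequence $(x_j)_{j\in\mathbb Z/m}$, defined up to an additive constant, with density proportional to $\prod_jp(x_{j+1}-x_j)$.

\begin{defs}
The \emph{standard weighted tree} with prescribed degrees is the following random shape.
\begin{itemize}
\item The plane tree $T$ is uniform among those with these degrees.
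\item Given $T$, the numbers $\log a_c$ around the different vertices are independent bridges. The matching condition fixes their additive constants up to a common one.
\item $\lambda_e=E_e/h_e$, where the $E_e$ are exponential variables of mean one, independent of each other and of $(T,a)$.
\end{itemize}
\end{defs}

Thus, given $T$, the labels change by independent increments at the vertices of a path. For binary trees the limit of such labels is known. Let $\mathbf e$ be the normalized Brownian excursion on $[0,1]$. The \emph{head of the Brownian snake} is the continuous process $Z$ which, given $\mathbf e$, is centered Gaussian with covariance $\E[Z_sZ_t\mid\mathbf e]=\min_{[s,t]}\mathbf e$. The following is a special case of \cite[Theorem 1]{Mk}.

\begin{NNths}[J.-F. Marckert]
Take a uniform rooted binary plane tree with $M$ vertices. Give the root the label $0$. At each inner vertex, obtain the labels of the two children by adding an independent copy of a fixed random pair, whose coordinates are centered, have variance $\beta^2>0$ and have a finite moment of order larger than four. List the labels in depth-first order and interpolate to get a function on $[0,1]$. Divided by $\sqrt2\,\beta M^{1/4}$, this function converges in law to $Z$ for the uniform topology.
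\end{NNths}

We put $\Delta=\max Z-\min Z$, and we denote by $\xi$ the image of the Lebesgue measure of $[0,1]$ by $Z-\min Z$. The support of $\xi$ is $[0,\Delta]$. Almost surely $\xi$ has a density \cite{BJ}, and hence has no atom.

\section{The Masur--Veech measure for the Riemann sphere}

Assume that $P_{k-1}$ and $P_k$ are poles. Let $\mathcal Y$ be the space of pairs $(S,\gamma)$, where $S\in\Q$ and $\gamma$ is a horizontal saddle connection of length one joining $P_{k-1}$ to $P_k$. In period coordinates $\mathcal Y$ is an affine subspace, so it carries a Lebesgue measure. We will see that $e^{-\Area}\times$Lebesgue is finite on $\mathcal Y$, and we denote by $\nu$ the proportional probability measure. It is the law of a surface seen from a typical saddle connection; section \ref{sec:hyp} makes this precise.

We start with two lemmas, a geometric one and a computational one.

\begin{lem}\label{lem:cut}
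Assume that $S$ has no vertical saddle connection.
\begin{itemize}
\item[a)] Let $\gamma$ be a horizontal saddle connection joining two poles. Then $S$ cut along $\gamma$ is the disc of a unique weighted tree, whose vertices are the other singularities, and $\Lambda=|\gamma|$.
\item[b)] Let $I$ be a horizontal segment from a pole to a regular point $O$, and assume that the vertical leaf of $O$ meets no singularity. Then the same holds for $I$, except that the tree has one more vertex $O$, of degree three, with exactly one corner equal to zero.
\end{itemize}
\end{lem}

\begin{proof}
The cut surface is a disc. Its boundary is horizontal and has angle $\pi$ at every point, except for an angle $2\pi$ at $O$. Extend the vertical separatrices of the interior singularities, and the two vertical half-leaves from $O$, until they reach the boundary. They do so by Keane's criterion, which also shows that every other vertical leaf crosses the disc from boundary to boundary. The complement of these segments is therefore a union of rectangles. Each vertical side of a rectangle contains exactly one interior singularity, or the point $O$. Join the two such points of each rectangle by an edge. The resulting graph is a deformation retract of the disc, so it is a plane tree. Its corners correspond to the segments that we have drawn, together with a segment of length zero at $O$.
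\end{proof}

Conversely, choose a point on the boundary of $D(T,a,\lambda)$ and fold the boundary in two at this point. This gives a sphere with a horizontal saddle connection joining two poles. If one corner of a trivalent vertex is zero, this vertex lies on the boundary, and folding there gives the situation b).

Fix the degrees of the vertices, and let $M$ be the number of edges. For each plane tree $T$, the vectors $a$ that satisfy the matching condition form an open cone in a rational subspace. We give it the Lebesgue measure $da$ normalized by the integer points. Let $\mathfrak m$ be the sum over $T$ of the measures $\delta(\Lambda-1)\,d\lambda\,da$.

\begin{lem}\label{lem:law}
The measure $\exp(-\sum\lambda_eh_e)\,\mathfrak m$ is finite. After normalization, the shape is the standard weighted tree, and it is independent of the area $\sum\lambda_eh_e$.
\end{lem}

\begin{proof}
Color the vertices of $T$ alternately black and white. Let $h_e^+$ and $h_e^-$ be the sums of the two corners at the black and at the white end of $e$. The map $a\mapsto(h_e^+-h_e^-)_e$ sends the basis vector of a corner lying between $e$ and $e'$ to $\pm(e+e')$, and that of a leaf to $\pm2e$. Any two edges are connected by a chain of corners. So, over $\mathbb Z$, the cokernel of this map has order two, whatever $T$ is. Hence
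\[
da=2\prod_cda_c\prod_e\delta(h_e^+-h_e^-).
\]
Put $E_e=\lambda_eh_e$, so that $d\lambda_e=dE_e/h_e$, and note that
\[
\frac{\delta(h_e^+-h_e^-)}{h_e}=\frac{\delta(\log h_e^+-\log h_e^-)}{h_e^+\,h_e^-}.
\]
Give each of the two factors of the denominator to the corresponding end of $e$. A vertex with corners $a_j=e^{x_j}$, $j\in\mathbb Z/m$, then receives the measure
\begin{equation}\label{eq:vertex}
\prod_j\frac{da_j}{a_j+a_{j+1}}=\prod_j\frac{dx_j}{2\cosh\frac{x_{j+1}-x_j}2}.
\end{equation}
This is the product of the law of a bridge, of the Lebesgue measure $dc$ on its additive constant, and of the number $\omega_m=\pi^mp^{*m}(0)$.

As $T$ is a tree, the functions $\delta(\log h_e^+-\log h_e^-)$ eliminate all the additive constants but one, with Jacobian one. Call $c$ the remaining constant. Then $\Lambda=\sum E_e/h_e=e^{-c}\bar\Lambda$, where $\bar\Lambda$ does not depend on $c$, and
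\[
\int\delta(e^{-c}\bar\Lambda-1)\,dc=1 .
\]
What remains is $2\prod_v\omega_{m_v}$ times the product of the laws of the bridges and of the measures $e^{-E_e}dE_e$. The constant depends only on the degrees $m_v$, so $T$ is uniform. Finally the shape depends on the $E_e$ only through their ratios, and these are independent of the area $\sum E_e$.
\end{proof}

\begin{ths}\label{th:exact}
Let $\Q(d_1,\dots,d_{k-2},-1,-1)$ be any stratum on $\CP$, and let $(S,\gamma)$ have law $\nu$. Then the shape of $S$ cut along $\gamma$ is the standard weighted tree with degrees $d_1+2,\dots,d_{k-2}+2$. The point $P_k$ is uniform on the boundary of the disc. The shape, the position of $P_k$ and the area are independent.
\end{ths}

\begin{proof}
In a chart of $\mathcal Y$, the real part of the period of a saddle connection is an affine function. It vanishes identically only if the period is identically zero, since a class whose real period is constant on $\mathcal Y$ is a multiple of the class of $\gamma$. So almost every pair has no vertical saddle connection. By Lemma \ref{lem:cut} and its converse, the data $(T,a,\lambda)$ with $\Lambda=1$, together with the position $t$ of $P_k$ on the boundary, parametrize $\mathcal Y$ up to a null set. We measure $t$ from the foot of one of the vertical segments.

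We compare the lattices. Every path between singularities is homotopic to a concatenation of the vertical segments $a_c$ and of pieces of $\gamma$ bounded by their feet and by the two poles. Conversely, going from $P_k$ along $\gamma$ and then along one of the vertical segments gives a path between singularities. So all periods lie in $\mathbb Z+i\mathbb Z$ if and only if $t$, the $\lambda_e$ and the $a_c$ are integers. Hence the Lebesgue measure on $\mathcal Y$ is $\mathfrak m\otimes dt$, with the same normalization for all trees. The variable $t$ runs over a circle of length two, and Lemma \ref{lem:law} concludes the proof.
\end{proof}

\begin{cor}\label{cor:gap}
Under $\nu$, the gap $G(S,\gamma)$ has the law of
\begin{equation}\label{eq:G}
\Bigl(\max_eh_e\Bigr)\,\frac{\sum_eE_e/h_e}{\sum_eE_e}
\end{equation}
for the standard weighted tree. As $k\to\infty$,
\[
\log G=\max_eX_e-\min_eX_e+O(\log k)\quad\text{in probability}.
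\]
\end{cor}

\begin{proof}
The first assertion is the definition of $G$. Let $E_*$ be the variable attached to an edge of minimal height. The ratio of \eqref{eq:G} to $\max h_e/\min h_e$ lies between $E_*/\sum E_e$ and $1$.
\end{proof}

\begin{rem}
We check in the appendix that
\[
2\,\omega_{d+2}=\pi^d\int_0^\pi\sin^{d+1}\theta\,d\theta .
\]
This is the factor $v(d)$ in the formula $\operatorname{Vol}\Q_1=2\pi^2\prod v(d_i)$ of \cite{AEZ}. It appears here as the probability density that a random walk returns to its starting point after $d+2$ steps, multiplied by $2\pi^{d+2}$.
\end{rem}

\section{Filling time in the principal strata}

In this section $S$ has law $\mu_1$ on $\Q_1(1^{n-4},-1^n)$, with $n\ge5$. We denote by $I_L$ the initial segment of length $L$ of the horizontal separatrix of a fixed pole. Choose a sequence $\varepsilon_n>0$ such that
\[
\sqrt n\,\varepsilon_n\to0\qquad\text{and}\qquad n^{-1/4}\log\varepsilon_n\to0,
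\]
for instance $\varepsilon_n=1/n$. Let $U_n(L)$ be the closed $\varepsilon_n$-neighborhood of $I_L$ in the flat metric, and put
\[
F_n=\inf\{L:\ U_n(L)=S\},\qquad b_n=\pi\,(2n/9)^{1/4}.
\]

\begin{ths}\label{th:fill}
As $n\to\infty$, we have the convergences in law
\[
\frac{\log F_n}{b_n}\longrightarrow\Delta,\qquad\text{and}\qquad
\Area U_n(e^{tb_n})\longrightarrow\xi([0,t])\quad\text{for each }t>0 .
\]
\end{ths}

The segment $I_L$ is not a saddle connection, so Theorem \ref{th:exact} does not apply directly. However, when all the zeroes are simple, its complement has a law that is just as explicit.

\begin{prop}\label{prop:slit}
Take the standard weighted tree with $n-1$ leaves and $n-3$ vertices of degree three. Let $a_*$ be its smallest corner, and subtract $a_*$ from all the corners. For every $L>0$, the result has the law of the shape of $S$ cut along $I_L$, up to the numbering of the vertices. Moreover, $2a_*\Lambda$ is an exponential variable of mean one.
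\end{prop}

\begin{proof}
Since $\mu_1$ is invariant under $g_t$, the law of the shape does not depend on $L$. So we may take $L=1$, and give $S$ the law proportional to $e^{-\Area}\times$Lebesgue on the whole stratum. Lemma \ref{lem:cut} b) applies to almost every $S$. The tree has $n-1$ leaves and $n-3$ trivalent vertices, one of which is $O$. Compare the lattices as in the proof of Theorem \ref{th:exact}, with $O$ treated as a marked point at distance one from the pole. We find that the Lebesgue measure is the sum, over the trees and over the choices of the vanishing corner $c$ at $O$, of $\delta(\Lambda-1)\,d\lambda\,da'$. Here $da'$ is the lattice measure on the face $\{a_c=0\}$ of the cone of corners.

Now consider the measure $\mathfrak m$ for the same degrees. The corner of a leaf is the mean of two corners of the adjacent trivalent vertex. So, almost everywhere, the smallest corner is unique and belongs to a trivalent vertex. The vector $\mathbf 1$, all of whose corners equal one, satisfies the matching condition. The map $(a',s)\mapsto a'+s\mathbf 1$ is unimodular, and it sends $\{a_c=0\}\times(0,\infty)$ onto the set where the smallest corner is $c$. It increases the area by $2s\Lambda=2s$. Therefore $e^{-\Area}\mathfrak m$ is the product of $e^{-2s}ds$ and of the measure found in the previous paragraph, summed over the possible numbers of the vertex $O$. We conclude by Lemma \ref{lem:law}.
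\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fill}]
\emph{The labels.} Consider the standard weighted tree of Proposition \ref{prop:slit}. Root it at a leaf. Its $M=2n-5$ edges are then the vertices of a uniform rooted binary tree.

At a trivalent vertex, the three heights $h_0,h_1,h_2$ determine the corners, and are only constrained by the triangle inequalities. The measure \eqref{eq:vertex} is proportional to $dh_0\,dh_1\,dh_2/(h_0h_1h_2)$. Take $h_0=1$ and integrate over $|1-h_1|<h_2<1+h_1$. We find that $y=\log(h_1/h_0)$ has a density proportional to
\[
\log\coth\frac{|y|}2=2\sum_{j\text{ odd}}\frac{e^{-j|y|}}j .
\]
This function has integral $4\sum_{j\text{ odd}}j^{-2}=\pi^2/2$, and second moment $8\sum_{j\text{ odd}}j^{-4}=\pi^4/12$. So the increments of the labels are symmetric, with exponential tails and variance $\beta^2=\pi^2/6$. Since $\sqrt2\,\beta M^{1/4}\sim b_n$, Marckert's theorem shows that the labels divided by $b_n$ converge to $Z$.

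Put $\bar X_e=X_e-\min X$. The $E_e$ are independent of the labels, so the law of large numbers gives
\begin{equation}\label{eq:profile}
\Bigl(\frac{\sum_eE_e\,\delta_{\bar X_e/b_n}}{\sum_eE_e},\ \max_e\frac{\bar X_e}{b_n}\Bigr)\longrightarrow(\xi,\Delta)\quad\text{in law}.
\end{equation}

\emph{The rectangles.} Fix $t>0$ and let $L=e^{tb_n}$. Put $h'_e=h_e-2a_*$ and $A'=\sum\lambda_eh'_e=\sum E_e-2a_*\Lambda$. By Proposition \ref{prop:slit}, we may realize $S$ cut along $I_L$ as a union of rectangles of heights and areas
\[
H_e=\frac{h'_e\Lambda}{LA'},\qquad \alpha_e=\frac{\lambda_eh'_e}{A'} .
\]
We have $\sum_e|\lambda_eh_e'-E_e|=2a_*\Lambda$, which is of order one, while $\sum E_e$ is of order $n$. So the numbers $\alpha_e$ may replace the weights in \eqref{eq:profile}.

Let $h_{\min}$ be the smallest height, and $E_*$ the corresponding exponential variable. Then $E_*\le\Lambda h_{\min}\le\sum E_e$. Also $2a_*\le h_{\min}$, so that $h_e/2\le h_e'\le h_e$ whenever $h_e\ge2h_{\min}$. It follows that
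\[
\max_e\bigl|\log^+(LH_e)-\bar X_e\bigr|=O(\log n)\quad\text{in probability}.
\]
Put $R_e=\log^+(LH_e)/b_n$ and $\xi_n=\sum\alpha_e\delta_{R_e}$. We have shown that $(\xi_n,\max R_e)$ converges in law to $(\xi,\Delta)$.

\emph{The neighborhood.} Fix $0<\eta<t$. If $R_e\le t-\eta$, then $H_e\le e^{-\eta b_n}\le\varepsilon_n$ for large $n$, and the rectangle $e$ is contained in $U_n(L)$.

Conversely, consider a shortest path from a point of $U_n(L)$ to $I_L$. Either it meets a singularity or the endpoint $O$, or it is a vertical segment. The total cone angle at the singularities and at $O$ is less than $4\pi n$, so the points of the first kind have area at most $2\pi n\varepsilon_n^2=o(1)$. If $R_e>t+\eta$, the points of the second kind fill a proportion at most $2\varepsilon_ne^{-\eta b_n}=o(1)$ of the rectangle $e$. Hence
\[
\xi_n([0,t-\eta])\le\Area U_n(L)\le\xi_n([0,t+\eta])+o(1),
\]
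where the error is deterministic. As $\xi$ has no atom, this proves the second assertion.

If $\max R_e\le t-\eta$, then $U_n(L)=S$. If $U_n(L)=S$, then $\xi_n((t+\eta,\infty))=o(1)$. Since the support of $\xi$ is $[0,\Delta]$, all the limit points of $\PP(F_n\le L)$ lie between $\PP(\Delta<t-\eta)$ and $\PP(\Delta\le t+\eta)$. This proves the first assertion.
\end{proof}

\begin{rem}
The mean of $\xi([0,t])$ is equivalent to $\frac2{21}t^4$ as $t\to0$, see \cite{LW}. So, at the beginning of the regime described by the theorem, the visited area grows like the fourth power of the logarithm of the length.
\end{rem}

\section{Gaps in an arbitrary stratum}

We return to a general stratum $\Q(d_1,\dots,d_k)$ on $\CP$, and we put
\[
\sigma=\Bigl(\sum_id_i^2\Bigr)^{1/2}\ \ge\ \sqrt k .
\]

\begin{ths}\label{th:all}
For every $\eta>0$ there exists $C$ such that, for every stratum on $\CP$ with $k\ge C$ singularities,
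\[
\nu\Bigl(C^{-1}\sqrt\sigma\le\log G(S,\gamma)\le C\sqrt\sigma\Bigr)\ge1-\eta .
\]
\end{ths}

The exponent $\sqrt\sigma$ is of order $k^{1/4}$ when the zeroes have bounded orders, and of order $k^{1/2}$ when their number is bounded.

\begin{proof}
Since $\log k=o(\sqrt\sigma)$, Corollary \ref{cor:gap} reduces the statement to two bounds on $\max X-\min X$ for the standard weighted tree. These are Lemmas \ref{lem:up} and \ref{lem:low} below.
\end{proof}

Root the tree at a leaf, say $P_{k-2}$. List the other $M=k-3$ vertices in depth-first order as $v_1,\dots,v_M$, and write $X_i$ for the label of the edge joining $v_i$ to its parent. A vertex $v$ of order $d_v$ has $d_v+1$ children, and $\sum_id_{v_i}=-1$. By the cycle lemma, the list is a cyclic shift of a uniform permutation of these vertices. The same holds for the mirror image of the tree.

We also use the following remark. Given the underlying tree without its plane structure, the cyclic orders at the vertices are independent and uniform.

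\begin{lem}\label{lem:up}
The variables $(\max X-\min X)/\sqrt\sigma$ are bounded in probability, uniformly over all strata.
\end{lem}

\begin{proof}
We bound distances in the tree in two steps, and then the labels.

\emph{Step 1.} Let $\rho(r)$ be the maximum of $-\sum_{i\in J}d_{v_i}$ over the cyclic intervals $J$ of length at most $r$. We claim that, with a probability that tends to one as $K\to\infty$, uniformly in the stratum,
\begin{equation}\label{eq:drop}
\rho(r)\le20K\sigma\,(r/M)^{1/3}\quad\text{for all }1\le r\le M.
\end{equation}
As $\rho$ is invariant under cyclic shifts, we may work with a uniform permutation.

Let $\Sigma_r$ be the sum over a fixed interval of length $r$. It is a sum of $r$ numbers drawn without replacement from a population bounded below by $-1$, with mean $-1/M$ and mean square at most $\sigma^2/M$. Put $\theta=\sigma^{-1}\sqrt{M/r}\le1$. By Hoeffding's comparison with sampling with replacement \cite[Theorem 4]{Ho}, and the inequality $e^u\le1+u+u^2$ for $u\le1$,
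\[
\E\,e^{-\theta\Sigma_r}\le\Bigl(1+\frac\theta M+\frac{\theta^2\sigma^2}M\Bigr)^r\le e^2 .
\]
So $\Sigma_r<-K\sigma(r/M)^{1/3}$ has probability at most $\exp(2-K(M/r)^{1/6})$. Sum this over the dyadic intervals of $[1,M]$. The total is at most $\sum_{i\ge0}2^{i+1}\exp(2-K2^{i/6})$, which tends to zero as $K\to\infty$. A cyclic interval is a disjoint union of dyadic intervals, with at most four of each length. Summing a geometric series gives \eqref{eq:drop}. The same bound holds for the function $\rho'$ of the mirror tree.

\emph{Step 2.} Let $i<i'$, and consider the path of edges from the parent edge of $v_i$ to that of $v_{i'}$. At each of its $q$ inner vertices $v$, let $j_v\ge1$ be the distance between the two edges of the path in the cyclic order. Put $D(i,i')=\sum j_v$.

Let $N$ be the number of subtrees that hang on the path on the side which the depth-first order visits between $v_i$ and $v_{i'}$. Then $D(i,i')\le N+q$, and these subtrees have at most $i'-i$ vertices in total. Those attached to the ascending part of the path, or to the last common ancestor, are consecutive in depth-first order. Those attached to the descending part are consecutive in the order of the mirror tree. Each complete subtree has total order $-1$. Hence $N\le\rho(i'-i)+\rho'(i'-i)$.

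The inner vertices of a path have degree at least three. Given the tree without its plane structure, each of them has a subtree on a prescribed side of the path with probability at least $1/2$, independently of the others. By Chernoff's bound, fewer than $q/4$ of them do so with probability at most $e^{-q/16}$. There are at most $2k^2$ choices of a path and a side. So, with probability at least $1-2k^{-2}$, we have $q\le4N+64\log k$ for all of them. Since $\sigma M^{-1/3}\ge k^{1/6}$, the term $\log k$ can be absorbed. Thus, with probability arbitrarily close to one for $K'$ large,
\begin{equation}\label{eq:holder}
D(i,i')\le K'\sigma\Bigl(\frac{i'-i}M\Bigr)^{1/3}\quad\text{for all }i<i'.
\end{equation}
(For bounded $k$ this is automatic.)

\emph{Step 3.} Condition on a plane tree that satisfies \eqref{eq:holder}. The difference $X_{i'}-X_i$ is a sum of independent variables, one for each inner vertex $v$ of the path. By Lemma A of the appendix, they are symmetric, and their $L^{12}$ norms are $O(\sqrt{j_v})$. The Marcinkiewicz--Zygmund inequality gives
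\[
\|X_{i'}-X_i\|_{12}\le C\,D(i,i')^{1/2}\le C\sqrt{K'\sigma}\,\Bigl(\frac{i'-i}M\Bigr)^{1/6}.
\]
Decomposing $i-1$ in base two, we obtain
\[
\bigl\|\max_i|X_i-X_1|\bigr\|_{12}\le C\sqrt{K'\sigma}\sum_{2^j\le M}\Bigl(\frac M{2^j}\Bigr)^{1/12}\Bigl(\frac{2^j}M\Bigr)^{1/6}\le C'\sqrt{K'\sigma}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:low}
Along any sequence of strata with $k\to\infty$, the variables $\sqrt\sigma/(\max X-\min X)$ are bounded in probability.
\end{lem}

\begin{proof}
Passing to a subsequence, we may assume that $\max d_i/\sigma$ converges.

Suppose that the limit is positive. Then some vertex has degree $m\ge c\sigma$. By Lemma A, the range of the labels around this vertex, divided by $\pi\sqrt m$, converges to the range of a Brownian bridge. This range is almost surely positive, and we are done.

Suppose that the limit is zero. The sum of the first $\lfloor M/2\rfloor$ orders in a uniform permutation, divided by $\sigma$, then converges to a normal law of variance $1/4$ \cite{Ha}. This is a sum over a cyclic interval of the depth-first list, so its absolute value is at most $1+\max_iW_i$, where $W_i=d_{v_1}+\dots+d_{v_{i-1}}\ge0$. The number $W_i$ counts the children of the ancestors of $v_i$ that come after $v_i$. It is therefore at most the sum of the degrees of these ancestors.

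Condition on the rooted tree without its plane structure. Choose a vertex $w$ for which the sum $B=\sum m_v$ of the degrees of its ancestors, the root excluded, is maximal. We have just seen that $\sigma/B$ is bounded in probability. The difference between the labels of the parent edge of $w$ and of the root edge is a sum of independent symmetric variables, one for each of these ancestors $v$. The position of the next edge of the path around $v$ is uniform. So, by Lemma A, the variable attached to $v$ has variance at least $cm_v$ and fourth moment at most $Cm_v^2$. As $\max m_v/B\to0$ in probability, Lyapunov's condition holds. The difference of labels is thus asymptotically normal, with variance at least $cB$, and the lemma follows.
\end{proof}

\section{Billiards and hyperelliptic connected components}\label{sec:hyp}

We now show that $\nu$ governs the long saddle connections of a single surface. From here on we forget the numbering of the singularities. Let $\mathcal Y_1\subset\mathcal Y$ be the set of pairs of area one. Let $\nu_1$ be the image of $\nu$ in $\mathcal Y_1$ under vertical rescaling, which changes neither the shape nor the gap.

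Let $S\in\Q_1$, and let $\gamma$ be a saddle connection joining two poles. Rotate $S$ so that $\gamma$ becomes horizontal, and then apply $g_{\log|\gamma|}$. This gives a point $S_\gamma\in\mathcal Y_1$. Let $\nu_{S,R}$ be the probability measure proportional to
\[
\sum_{|\gamma|\le R}|\gamma|^{-2}\,\delta_{S_\gamma}.
\]
The weights $|\gamma|^{-2}$ amount to averaging over the logarithm of the length.

\begin{ths}\label{th:indiv}
If the $\mathrm{SL}(2,\mathbb R)$-orbit of $S$ is dense in $\Q_1$, then $\nu_{S,R}$ converges weakly to $\nu_1$ as $R\to\infty$. In particular, the distribution of the gaps $G(S,\gamma)$ converges to the law of \eqref{eq:G}.
\end{ths}

\begin{proof}
The argument is the one of Eskin and Masur \cite{EM}, with a weight. For $x>0$, let $b_{x,y}\in\mathrm{SL}(2,\mathbb R)$ be the lower triangular matrix that sends $(1,0)$ to $(x,y)$. Fix $f\ge0$, continuous with compact support in $\{x>0\}$ and of integral one. Let $\psi$ be either in $C_c(\mathcal Y_1)$ or the constant one. Put
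\[
\varphi(S)=\sum_\gamma f(\hol\gamma)\,\psi\bigl(b_{\hol\gamma}^{-1}(S,\gamma)\bigr).
\]
In the first case $\varphi\in C_c(\Q_1)$. In both cases the convergence recalled in section \ref{sec:def} applies to $\varphi$.

In the coordinates $(S,\gamma)=b_{x,y}(S',\gamma')$, the Lebesgue measure on pairs is the product of $dx\,dy$ and of the Lebesgue measure on $\mathcal Y$. Rescaling $S$ to area one divides $(x,y)$ by $\sqrt{\Area}$ and rescales $S'$ vertically. By Theorem \ref{th:exact}, the area is independent of the rescaled pair. Hence $\int\varphi\,d\mu_1=c\int\psi\,d\nu_1$, where $c>0$ does not depend on $\psi$.

Now consider the contribution of a saddle connection $\gamma$ of large length $\ell$ to $\int_0^\tau\int_0^{2\pi}\varphi(g_tr_\theta S)\,d\theta\,dt$. If $\alpha$ is its angle with the horizontal after the rotation, its holonomy becomes
\[
(x,y)=(e^{-t}\ell\cos\alpha,\ e^t\ell\sin\alpha).
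\]
On the support of $f$ we have $t=\log\ell+O(1)$ and $\alpha=O(\ell^{-2})$. The Jacobian of $(t,\alpha)\mapsto(x,y)$ is $\ell^2\cos2\alpha$ in absolute value. The point where $\psi$ is evaluated is the image of $S_\gamma$ by a horizontal shear of size $\ell^{-2}|\tan\alpha|$. So, if $\log\ell\le\tau-O(1)$, the contribution is $2\ell^{-2}(\psi(S_\gamma)+o(1))$, where the factor two comes from the two orientations.

By Masur's quadratic upper bound \cite{Ma}, the errors add up to $o(\tau)$, and the saddle connections with $\log\ell=\tau+O(1)$ contribute $O(1)$. Therefore
\[
\frac1\tau\sum_{|\gamma|\le e^\tau}|\gamma|^{-2}\psi(S_\gamma)\longrightarrow\pi c\int\psi\,d\nu_1 .
\]
Dividing by the same limit for $\psi=1$ proves the first assertion. The gap is continuous on each of the open sets parametrized by $(T,a,\lambda,t)$. These have full measure, so the second assertion follows from Corollary \ref{cor:gap}.
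\end{proof}

Consider a family of polygons with horizontal and vertical sides and with prescribed angles $(d_i+2)\pi/2$, as in \cite{AEZ}. Doubling a polygon gives a surface of $\Q(d_1,\dots,d_k)$. The generalized diagonals joining two corners of angle $\pi/2$ give the saddle connections joining two poles.

\begin{cor}\label{cor:bill}
The conclusion of Theorem \ref{th:indiv} holds for the double of almost every polygon of the family.
\end{cor}

\begin{proof}
Discard the two sides adjacent to a corner of angle $\pi/2$. The other $k-2$ sides give period coordinates. Their periods are real or purely imaginary, and their lengths are free parameters. So the family is an open subset of a real form of $\mathbb C^{k-2}$, and it meets every proper complex subspace in a null set. There are only countably many proper orbit closures.
\end{proof}

We finally turn to the components $\mathcal H^{hyp}(2g-2)$ and $\mathcal H^{hyp}(g-1,g-1)$, for $g\ge2$. According to Kontsevich and Zorich \cite{KZ}, they consist of the orientation covers of the surfaces of $\Q(m-2,-1^{m+2})$, with $m=2g-1$ and $m=2g$ respectively. We represent each maximal cylinder by the closed geodesic $c$ in its middle.

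\begin{ths}\label{th:hyp}
Let $\tilde S$ be a surface whose orbit is dense in one of these two components. Give the weight $|c|^{-2}$ to each cylinder with $|c|\le R$. As $R\to\infty$, the distribution of the gaps $G(\tilde S,c)$ converges to the law of
\[
G_m=\Bigl(\max_jh_j\Bigr)\frac{\sum_jE_j/h_j}{\sum_jE_j},\qquad h_j=e^{x_j}+e^{x_{j+1}},
\]
where $(x_j)$ is a bridge of length $m$ and $E_1,\dots,E_m$ are independent exponential variables. Moreover, for every $u>0$,
\[
\lim_{g\to\infty}\PP\bigl(\log G_m\le\pi\sqrt{2g}\;u\bigr)=1-2\sum_{j\ge1}(4j^2u^2-1)\,e^{-2j^2u^2}.
\]
\end{ths}

\begin{proof}
Let $S$ be the quotient sphere. A regular closed geodesic of $S$ splits it into two discs, and the orders of the singularities in each disc add up to $-2$. The disc that does not contain the zero thus contains exactly two poles. On that side, the cylinder is bounded by a saddle connection $\gamma$ joining them. This is the half-pillowcase of configuration d) in \cite{Bo}. Its preimage is a maximal cylinder of $\tilde S$, whose middle geodesic $c$ is the preimage of $\gamma$.

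Conversely, the preimage of any saddle connection joining two poles is such a geodesic. So the cylinders of $\tilde S$ correspond bijectively to these saddle connections. The length and the area are both doubled, and the return times are unchanged, so $G(\tilde S,c)=G(S,\gamma)$.

The tree is a star with $m$ edges, and the first assertion follows from Theorem \ref{th:indiv}. By Corollary \ref{cor:gap} and Lemma A, $\log G_m/(\pi\sqrt m)$ converges in law to the range of a Brownian bridge. The distribution function of this range is the series in the statement \cite{Ku}.
\end{proof}

\appendix
\section*{Appendix. Estimates on bridges}

The Fourier transform of $p$ is $1/\cosh(\pi s)$. So $p$ has variance $\pi^2$, and since this transform is positive,
\[
\sup p^{*m}=p^{*m}(0)=\frac1{2\pi}\int_{\mathbb R}\frac{ds}{\cosh^m(\pi s)}=\frac1{2\pi^2}\int_0^\pi\sin^{m-1}\theta\,d\theta .
\]
The last equality comes from the substitution $\sin\theta=1/\cosh(\pi s)$. This gives the value of $\omega_m$ announced in section 2. It also shows that $p^{*m}(0)$ is of order $m^{-1/2}$.

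\begin{APlem}
Let $(x_j)$ be a bridge of length $m\ge3$, and let $y_j=\log(e^{x_j}+e^{x_{j+1}})$.
\begin{itemize}
\item[a)] The variable $y_j-y_0$ is symmetric. For each $q\ge1$ and $0<j<m$, we have $\|y_j-y_0\|_q\le C_q\sqrt{\min(j,m-j)}$.
\item[b)] As $m\to\infty$, the process $(y_{\lfloor mt\rfloor}-y_0)/(\pi\sqrt m)$, $t\in[0,1]$, converges in law to a Brownian bridge.
\item[c)] If $J$ is uniform in $\{1,\dots,m-1\}$ and independent of the bridge, then $\E(y_J-y_0)^2\ge cm$.
\end{itemize}
The constants $C_q$ and $c>0$ do not depend on $m$.
\end{APlem}

\begin{proof}
The law of the bridge is invariant under rotations and reflections of the indices. The reflection $i\mapsto j+1-i$ exchanges $y_0$ and $y_j$, which gives the symmetry.

For the bound in a) we may assume $j\le m/2$. With respect to independent steps of law $p$, the first $j+1$ steps of the bridge have a density bounded by $p^{*(m-j-1)}(0)/p^{*m}(0)$. Since $m-j-1\ge m/6$, this is bounded by a universal constant. We also have
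\begin{equation}\label{eq:xy}
|y_i-x_i-\log2|\le|x_{i+1}-x_i| .
\end{equation}
So a) follows from the usual bound on the moments of a centered random walk.

The process $(x_{\lfloor mt\rfloor}-x_0)/(\pi\sqrt m)$ converges to a Brownian bridge by the invariance principle for conditioned sums \cite{Li}. Each step has a density bounded by a constant times $p$, so the largest step is $O(\log m)$ in probability. With \eqref{eq:xy}, this proves b).

The expectation in c) is positive for each $m\ge3$. By b) and Fatou's lemma, its ratio to $m$ has a positive lower limit.
\end{proof}

\end{document}
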